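\documentclass{amsart}
\usepackage{enumerate, amssymb}

\def\lto{\longrightarrow}
\def\xto{\xrightarrow}

\newcommand{\calb}{{\mathcal B}}
\newcommand{\calc}{{\mathcal C}}
\newcommand{\cald}{{\mathcal D}}
\newcommand{\cale}{{\mathcal E}}
\newcommand{\calf}{{\mathcal F}}
\newcommand{\calg}{{\mathcal G}}
\newcommand{\calj}{{\mathcal J}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\calz}{{\mathcal Z}}
\newcommand{\bbba}{{\mathbb A}}
\newcommand{\bbbc}{{\mathbb C}}
\newcommand{\bbbl}{{\mathbb L}}
\newcommand{\bbbp}{{\mathbb P}}
\newcommand{\bbbq}{{\mathbb Q}}
\newcommand{\bbbs}{{\mathbb S}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}

\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
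\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
\newtheorem{sit}[defn]{}

\begin{document}
\title[Obstructions that survive semiregularity]{The obstructions that
survive the semiregularity map of a singular space, via cyclic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buchweitz and Flenner defined a semiregularity map for perfect complexes on
singular spaces, with values in Hochschild homology, and showed that it
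annihilates curvilinear obstructions. We determine its values on all other
obstructions. For a scheme of finite type over a number field and any small
extension of Artin algebras, we compute the set of these values in terms of the
Hodge--to--de Rham differentials of the scheme and of the algebra.

It follows that the map annihilates all obstructions if and only if
$\HH_{-2}\to\HC_{-2}$ is injective. This is a converse to a theorem of Pridham.

In particular, the annihilation of obstructions, known for smooth projective
varieties, fails for vector bundles on a Fano hypersurface with one terminal
singular point and on a compact complex manifold. We also deduce that the
Hilbert scheme of points of $\bbba^3$ has singularities that are not
quasihomogeneous.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section*{Introduction}

Let $\calf_0$ be a perfect complex on a complex space $X$, or on a scheme of
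characteristic zero. In \cite{BF1,BF2}, Buchweitz and Flenner constructed the
{\em semiregularity map}
$$
\sigma=\Tr(\exp(-\At_{\calf_0})\circ{?}):\Ext^2_X(\calf_0,\calf_0)\lto
\bigoplus_{p\ge0}H^{p+2}(X,\Lambda^p\bbbl_X)\cong\HH_{-2}(X)\,,
$$
where the last isomorphism is their decomposition theorem. They proved that
$\sigma$ annihilates the curvilinear obstructions to deforming $\calf_0$,
extending work of Bloch \cite{Blo}. They also suggested that $\sigma$ should
come from a morphism to an unobstructed deformation theory, in which case it
would annihilate every obstruction.

For smooth projective varieties this is now a theorem of Pridham \cite{Pri};
see Bandiera, Lepri and Manetti \cite{BLM} for another proof in the case of
sheaves, and \cite{IM} for earlier work. What Pridham proves, for singular $X$
as well, is that obstructions vanish after composing $\sigma$ with the map
$\HH_{-2}(X)\to\HC_{-2}(X)$ to cyclic homology. In the smooth projective case
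that map is injective by Hodge theory. As far as we know, it has remained open
whether $\sigma$ itself annihilates all obstructions on singular varieties or on
non--K\"ahler manifolds.

We show that it does not, and we find exactly what is left over. The
differentials $d_1,d_2,\dots$ of the Hodge--to--de Rham spectral sequence define
an increasing filtration
$$
0=\calb_0(X)\subseteq\calb_1(X)\subseteq\cdots\subseteq\HH_{-2}(X)\,,
$$
in which $\calb_r(X)$ consists of the classes hit by $d_1,\dots,d_r$. Its union
is the kernel of $\HH_{-2}(X)\to\HC_{-2}(X)$. For a small extension $A'\to A$ of
Artin algebras with kernel $J$, the same spectral sequence for $A$ defines a
finite decreasing filtration
$$
J\supseteq J_1=\Ker(d:J\to\Omega^1_{A'}\otimes_{A'}A)\supseteq J_2\supseteq\cdots\,.
$$
Our main result, Theorem \ref{main}, concerns a separated scheme $X$ of finite
type over a field algebraic over $\bbbq$. It says that
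$$
\bigl\{\,\sigma(\ob(\calf))\bigm|\calf\text{ perfect on }X\times\Spec A\,\bigr\}
=\sum_{r\ge1}\calb_r(X)\otimes J_r\,,
$$
where $\ob(\calf)$ is the obstruction to lifting $\calf$ to $A'$. The inclusion
from left to right holds over every field of characteristic zero. It contains
the statements on constant families from \cite{BF1} and \cite{Pri} just
recalled, in the algebraic setting. Since $J_r$ can be nonzero for every $r$,
the opposite inclusion shows that a linear form on $\HH_{-2}(X)$ kills the images
of all obstructions only if it factors through $\HC_{-2}(X)$. The passage to
cyclic homology in \cite{Pri} is therefore forced.

The mechanism can be seen on modules of finite length over a polynomial ring in
three variables. A flat family over $A$ is a triple of commuting matrices
$T_1,T_2,T_3$. After lifting them to $A'$, the obstruction is given by their
commutators, and a typical component of its image under $\sigma$ is
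$$
w=\Tr(\tilde T_1[\tilde T_2,\tilde T_3])\in J\,.
$$
The partial derivatives of this cubic form are the entries of the commutators,
so $w$ lies in $J_1$. If $A$ is graded, Euler's formula gives $J_1=0$. But $J_1$
is nonzero when $A'\to A$ is the map from the Milnor algebra to the Tjurina
algebra of $x^5+y^5+x^2y^2$. The problem is then to find matrices with $w\ne0$,
and we do not write them down. Instead, we use the relation between the
semiregularity map and the Chern character from \cite{BF2} to identify
$\sigma(\ob(\calf))$ with a K\"unneth component of the Chern character of $\calf$
on the singular scheme $X\times\Spec A$. We construct a cycle in negative cyclic
homology that has the desired component, and Goodwillie's theorem on relative
$K$--theory supplies a complex with that Chern character.

Goodwillie's theorems were applied to semiregularity by Pridham \cite{Pri}, and
to $K_0$ of infinitesimal thickenings by Bloch, Esnault and Kerz \cite{BEK}. Here
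they serve to produce obstructed deformations.

The results have limits that should be stated. The equality above is proved for
schemes over algebraic extensions of $\bbbq$. For complex spaces we give
counterexamples but no complete description. We obtain no new case of the
variational Hodge conjecture, which is the main open problem behind
semiregularity.

Section 1 expresses $\sigma(\ob(\calf))$ through the Chern character. Section 2
introduces the two filtrations and constructs small extensions with $J_r\ne0$.
The main theorem is proved in Section 3. Section 4 applies it to projective
cones, to the Hilbert scheme of points, and to compact complex manifolds.

Throughout, $k$ is a field of characteristic zero. Unadorned tensor products,
differentials and Hochschild complexes are taken over $k$. An {\em Artin
algebra} is a finite dimensional commutative local $k$--algebra with residue
field $k$.

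\section{The Semiregularity Map and the Chern Character of a Deformation}

We fix a separated scheme $X$ of finite type over $k$ and a closed subset
$S\subseteq X$. Let $\calc=\Perf_S(X)$ be the DG category of perfect complexes
supported on $S$. If $S=X$, we drop $S$ from the notation.

\subsection{Hochschild homology and traces}

\begin{sit}\label{standard}
For a small DG category $\cald$, let $C(\cald)$ be its normalized Hochschild
complex, graded homologically, with differential $b$ and Connes operator $B$.
Let $u$ be a variable of degree $-2$ and set $D=b+uB$. The homology of
$(C(\cald)[[u]],D)$ is the negative cyclic homology $\HC^-(\cald)$. We use the
following standard facts.
\begin{enumerate}[\quad\rm (1)]
\item Morita equivalences induce quasiisomorphisms of Hochschild complexes
\cite{Ke1}.
\item For an algebra $A$, the shuffle product
$C(\cald)\otimes C(A)\to C(\cald\otimes A)$ is a quasiisomorphism. It is the
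constant term of a natural $k[u]$--linear map
$$
(C(\cald)\otimes C(A))[u]\lto C(\cald\otimes A)[u]
$$
that commutes with $D$; see \cite[4.3]{Lod} and \cite{Shk}.
\item The complex $C(\calc)$ computes, compatibly with $B$, the hypercohomology
with supports in $S$ of the sheafified Hochschild complex of $X$
\cite{Ke1,Ke2}.
\end{enumerate}
We write $\HH^S_n(X)=H_n(C(\calc))$, and similarly $\HC^S_n(X)$ for cyclic
homology. By the decomposition theorem \cite[3.1.3]{BF2},
$$
\HH^S_n(X)\cong\bigoplus_{p\ge0}H_S^{p-n}(X,\Lambda^p\bbbl_X)\,.
$$
\end{sit}

\begin{sit}\label{trace}
An endomorphism of an object $\calf_0$ of $\calc$ is a Hochschild chain of length
zero. This defines maps
$$
\sigma:\Ext^n_X(\calf_0,\calf_0)\lto\HH^S_{-n}(X)\,,
$$
and $\sigma(fg)=(-1)^{|f||g|}\sigma(gf)$ whenever both compositions are defined.
They are induced by the evaluation morphism from
$\calf_0^\vee\otimes\calf_0$ to the sheafified Hochschild complex. Under the
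decomposition above, $\sigma$ is the semiregularity map
$\Tr(\exp(-\At_{\calf_0})\circ{?})$, up to a nonzero normalizing factor on each
summand; see \cite[6.2]{BF2} and \cite{Pri}, where it is called the Lefschetz
map. The class $\ch(\calf_0)=\sigma(\id)$ is the {\em Chern character}. It is
additive on $K_0$.
\end{sit}

\subsection{Small extensions and their obstructions}

\begin{sit}\label{kappa}
A {\em small extension} is a surjection $\pi:A'\to A$ of Artin algebras whose
kernel $J$ is annihilated by the maximal ideal $\fm'$ of $A'$. Let $\fm$ be the
maximal ideal of $A$, and let $\varepsilon$ denote either residue map. Choose a
linear map $\rho:A'\to J$ with $\rho(1)=0$ and $\rho|J=\id$. For $a_1,a_2\in\fm$
with lifts $\tilde a_1,\tilde a_2$, the element
$$
e(a_1,a_2):=\rho(\tilde a_1\tilde a_2)\in J
$$
does not depend on the lifts. It defines a symmetric normalized Hochschild
cocycle, which represents the class of the extension in $\HH^2(A,J)$. Set
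$$
\kappa:C_2(A)\lto J\,,\qquad
\kappa(a_0[a_1|a_2])=\varepsilon(a_0)\,e(a_1,a_2)\,.
$$
Define also $\tilde\rho:C_1(A')\to J$ by
$\tilde\rho(a_0[a_1])=\varepsilon(a_0)\rho(a_1)$. The formula for $b$ gives
\begin{equation}\label{eq:kappa}
\kappa\circ\pi=-\tilde\rho\circ b\qquad\text{on }C_2(A')\,.
\end{equation}
In particular, $\kappa$ vanishes on boundaries and induces a map
$\kappa:\HH_2(A)\to J$. We extend it by zero to all other degrees.
\end{sit}

\begin{sit}\label{obstruction}
Put $X_A=X\times\Spec A$ and $\calc_A=\Perf_S(X_A)$. For $\calf$ in $\calc_A$,
let $\calf_0$ be its derived restriction to $X$. The class of $e$ is a morphism
$A\to J[2]$ in the derived category of $A$--bimodules. Its derived tensor product
with $\calf$ over $A$ is an element
$$
\ob(\calf)\in\Ext^2_{X_A}(\calf,\calf_0\otimes J)=
\Ext^2_X(\calf_0,\calf_0)\otimes J\,.
$$
This is the usual obstruction to lifting $\calf$ to $X_{A'}$; see \cite{Low}. If
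$\calf$ is given by a Maurer--Cartan element, then $\ob(\calf)$ is the class of
the curvature of any lift of that element. Its sign depends on conventions and
will play no role.

We say that $\sigma$ {\em annihilates all obstructions} of $\calf_0$ if
$\sigma(\ob(\calf))$ vanishes in $\HH^S_{-2}(X)\otimes J$ for every small
extension and every deformation $\calf$ of $\calf_0$ over its target.
\end{sit}

\subsection{The trace of an obstruction}

\begin{sit}\label{kuenneth}
The functor $\calc\otimes A\to\calc_A$ given by pullback is a Morita equivalence.
Indeed, it is fully faithful by flat base change. Suppose that a quasicoherent
complex on $X_A$, supported on $S$, is right orthogonal to its image. Then the
direct image of that complex on $X$ is right orthogonal to $\calc$, hence zero
by \cite[6.8]{Rou}, and so the complex is zero. The image is thus a set of
compact generators, and its thick closure is $\calc_A$. By \ref{standard},
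$$
\HH_0^S(X_A)\cong\bigoplus_{n\ge0}\HH^S_{-n}(X)\otimes\HH_n(A)\,.
$$
\end{sit}

The next result is the identity of \cite[6.3.2]{BF2}, with coefficients, for the
singular scheme $X_A$ over $k$.

\begin{prop}\label{formula}
Up to a universal sign, every $\calf$ in $\calc_A$ satisfies
$$
\sigma(\ob(\calf))=(\id\otimes\kappa)(\ch(\calf))
\qquad\text{in }\HH^S_{-2}(X)\otimes J\,.
$$
In particular, $\calf\mapsto\sigma(\ob(\calf))$ is a homomorphism on
$K_0(\calc_A)$ that vanishes on classes pulled back from $X$.
\end{prop}

\begin{proof}
Let $\calj$ be the $\calc_A$--bimodule
$(\calf,\calg)\mapsto\RHom(\calf_0,\calg_0)\otimes J$. With the usual signs,
$$
(c_1\otimes a_1,\,c_2\otimes a_2)\longmapsto c_1c_2\otimes e(a_1,a_2)
$$
is a Hochschild cocycle on $\calc\otimes A$ with values in $\calj$. By Morita
invariance, its class extends to a class $\tilde e\in\HH^2(\calc_A,\calj)$. As a
morphism of bimodules over $\calc\otimes A$, this class is $\id_\calc\otimes e$.
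Its component of length zero at $\calf$ is therefore $\ob(\calf)$.

Consider the composition
$$
\Theta:\HH_0(\calc_A)\xto{\ \tilde e\,\cap\ }\HH_{-2}(\calc_A,\calj)\lto
\HH_{-2}(\calc)\otimes J\,,
$$
where the second map is induced by restriction to $X$. The class $\ch(\calf)$ is
represented by the chain $\id_\calf$ of length zero. Its cap product with
$\tilde e$ is the chain $\ob(\calf)$ of length zero, so
$\Theta(\ch(\calf))=\sigma(\ob(\calf))$.

We can also compute $\Theta$ on $\calc\otimes A$. Take the shuffle product of a
chain $x\in C(\calc)$ with $y=a_0[a_1|\cdots|a_n]$, where $a_i\in\fm$ for
$i\ge1$. As $e$ is normalized, only the shuffles that begin with $a_1,a_2$
contribute to the cap product. If $n>2$, the resulting chains still contain
$a_3$, and restriction to $X$ kills them. If $n=2$, there is one such shuffle,
and it gives $x\otimes\kappa(y)$. Hence $\Theta=\id\otimes\kappa$.
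\end{proof}

\section{Two Filtrations from Cyclic Homology}

The Chern character lifts to negative cyclic homology, and this restricts its
K\"unneth components. We now work out the restriction.

\subsection{Mixed complexes}

\begin{sit}\label{filtrations}
Let $(M,b,B)$ be a mixed complex, not necessarily bounded. For $r\ge0$, equip
$M[u]/u^{r+1}$ with the differential $D$ and set
\begin{align*}
\calz_r(M)&:=\Imm\bigl(H(M[u]/u^{r+1})\lto H(M)\bigr)\,,\\
\calb_r(M)&:=\Ker\bigl(H(M)\xto{\ u^r\ }H(M[u]/u^{r+1})\bigr)\,.
\end{align*}
In the spectral sequence of the $u$--adic filtration, these are the classes
that survive $d_1,\dots,d_r$ and the classes that are hit by them. Thus
$\calz_0(M)=H(M)$ and $\calb_0(M)=0$, while $\calz_1(M)$ and $\calb_1(M)$ are the
kernel and the image of $B$ on $H(M)$. The cyclic homology of $M$ is the direct
limit of the groups $H(u^{-r}M[u]/uM[u])$, so
\begin{equation}\label{eq:union}
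\bigcup_r\calb_r(M)=\Ker\bigl(H(M)\to\HC(M)\bigr)\,.
\end{equation}
We write $c_0$ for the constant term of a polynomial $c$ in $u$.
\end{sit}

\begin{lem}\label{pairing}
Let $M,N$ be mixed complexes and $V$ a vector space. Let $\psi:N_2\to V$ be a
linear map that vanishes on boundaries, extended by zero to all of $N$.
\begin{enumerate}[\quad\rm (1)]
\item Let $r\ge0$ and $V=k$. If $\psi$ vanishes on $\calz_r(N)$, then
$\id\otimes\psi$ maps $\calz_r(M\otimes N)$ into $\calb_r(M)$.
\item Let $r\ge1$, let $y\in\calb_r(M)$ have degree $-2$, and let
$x\in\calz_{r-1}(N)$ have degree $2$. Then there is a $D$--cycle
$c\in(M\otimes N)[u]$ of degree $0$ with
$(\id\otimes\psi)[c_0]=y\otimes\psi(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the linear form $z\mapsto\psi(z_0)$ on $N[u]/u^{r+1}$ vanishes on all
$D$--cycles. It therefore equals $h\circ D$ for a linear form $h$ supported in
degree $1$. Define
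$$
\eta:N[u]/u^{r+1}\lto k[u]/u^{r+1}\,,\qquad
\eta(z)=\sum_{i=0}^{r}h(u^{r-i}z)\,u^i\,.
$$
This map is $k[u]$--linear of odd degree, and $\eta(Dz)=u^r\psi(z_0)$. If $c$ is
a cycle in $(M\otimes N)[u]/u^{r+1}$, then
$$
D\bigl((\id\otimes\eta)(c)\bigr)=(\id\otimes\eta D)(c)=
u^r(\id\otimes\psi)(c_0)\,.
$$
Thus the class of $(\id\otimes\psi)(c_0)$ lies in $\calb_r(M)$.

For (2), the hypotheses provide homogeneous polynomials $\alpha,\beta\in M[u]$
and $\alpha',\beta'\in N[u]$ with
$$
D\alpha=u^r\beta\,,\qquad[\beta_0]=y\,,\qquad
D\alpha'=u^r\beta'\,,\qquad[\alpha'_0]=x\,.
$$
Here $\alpha$ has odd degree and $\beta'$ has degree $2r+1$. Set
$c=\beta\otimes\alpha'-\alpha\otimes\beta'$. Then $u^rc=D(\alpha\otimes\alpha')$,
so $Dc=0$. Finally $\psi(\beta'_0)=0$ for degree reasons, which gives the stated
value.
\end{proof}

\subsection{The filtration on the kernel of a small extension}

\begin{defn}\label{defJ}
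Let $\calb^S_r(X)\subseteq\HH^S_{-2}(X)$ be the component of degree $-2$ of
$\calb_r(C(\calc))$. For a small extension $A'\to A$ with kernel $J$, set $J_0=J$
and
$$
J_r:=\kappa\bigl(\calz_{r-1}(C(A))\bigr)\subseteq J\qquad\text{for }r\ge1\,.
$$
\end{defn}

Both filtrations commute with extension of the ground field.

\begin{lem}\label{Jprops}
The decreasing filtration $(J_r)_r$ has the following properties.
\begin{enumerate}[\quad\rm (1)]
\item $J_1$ is the kernel of $d:J\to\Omega^1_{A'}\otimes_{A'}A$.
\item If $A$ admits a grading with $\fm$ in positive degrees, then $J_1=0$.
\item $J_r=0$ for $r\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
Recall that $C_1(A')/bC_2(A')=\Omega^1_{A'}$. For (1), let $z\in C_2(A)$ be a
cycle and let $\tilde z$ lift it. Then $b\tilde z$ maps to zero in $C_1(A)$, so
$$
b\tilde z=1[j]+\sum_i a_i[j_i]+\sum_i j'_i[a'_i]
$$
with $j,j_i,j'_i\in J$ and $a_i,a'_i\in\fm'$. By (\ref{eq:kappa}) we have
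$\kappa(z)=-j$. Since $a_i\,dj_i=-j_i\,da_i$, the displayed equation gives
$dj\in J\Omega^1_{A'}$. Conversely, if $dj\in J\Omega^1_{A'}$, then such an
equation holds for some $\tilde z$. Its image $z$ is a cycle with $\kappa(z)=-j$.

For (2), choose a surjection $P=k[x_1,\dots,x_n]\to A'$, with variables of
positive weights, such that the kernel $I$ of $P\to A$ is homogeneous. Let $I'$
be the kernel of $P\to A'$, so that $(x_1,\dots,x_n)I\subseteq I'$. By (1), an
element of $J_1$ has a representative $f\in I$ with $df\in I\Omega^1_P+dI'$.
After subtracting an element of $I'$, we may assume that all partial derivatives
of $f$ lie in $I$. The same then holds for each homogeneous component of $f$.
Euler's formula gives $f\in(x_1,\dots,x_n)I\subseteq I'$.

For (3), the complexes $C(A)[u]/u^{r+1}$ are finite dimensional in each degree.
Hence the spaces $\calz_r(C(A))_2$ stabilize, and by the Mittag--Leffler
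condition their stable value is the image of $\HC^-_2(A)$. Periodic cyclic
homology is invariant under nilpotent extensions \cite{Go1}, so
$\HP(A,\fm)=0$. It follows that $B:\HC_1(A)\to\HC^-_2(A)$ is surjective. The
stable value is therefore spanned by the classes of
$B(a[a'])=1[a|a']-1[a'|a]$. These are annihilated by $\kappa$, as $e$ is
symmetric.
\end{proof}

\subsection{Extensions with $J_r\ne0$}

\begin{sit}\label{milnor}
Let $f=x^5+y^5+x^2y^2$, and let $G=\bbbq[[x,y]]/(f_x,f_y)$ be its Milnor algebra.
The relations $xf_x=yf_y=0$ give $x^5=y^5=-\frac25x^2y^2$ in $G$. So the class of
$f$ is $g=\frac15x^2y^2$, and the class of its Hessian is $x^2y^2(400xy-44)$. The
Hessian generates the socle of $G$ \cite{SS}, hence so does $g$. Thus
$$
g\ne0\,,\qquad g^2=0\,,\qquad dg=0\ \text{ in }\Omega^1_G\,.
$$
We call $G\to G/(g)$ the {\em basic extension}. It is small, its kernel $J$ has
dimension one, and $J_1=J$ by \ref{Jprops}(1).
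\end{sit}

To go deeper into the filtration we use a construction of Gabber; see
\cite{MS}. We include the short proof.

\begin{lem}\label{gabber}
Every Artin algebra $R$ over $\bbbq$ embeds in an Artin algebra $R'$ such that
$\Omega^1_R\to\Omega^1_{R'}$ is zero.
\end{lem}

\begin{proof}
Treating algebra generators one after the other, it suffices to kill $da$ for
one element $a$ with $a^{n+1}=0$. Let $T=\bbbq[s]/(s^{n+1})$ act on $R$ through
$s\mapsto a$. Map $T$ to $G^{\otimes n}$ by $s\mapsto g_1+\dots+g_n$, where $g_i$
is the copy of $g$ in the $i$th factor. This map is injective, because $s^n$ goes
to $n!\,g_1\cdots g_n$. As $T$ is self--injective, it splits as a map of
$T$--modules. Hence $R\to R\otimes_TG^{\otimes n}$ is injective, and in the
target $da=\sum dg_i=0$.
\end{proof}

\begin{prop}\label{deep}
For every $r\ge1$ there is a small extension over $\bbbq$ with $\dim J=1$ and
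$J_r=J$.
\end{prop}

\begin{proof}
We first construct an Artin algebra $R$ and a nonzero element $t$ of its maximal
ideal that lies in $\calz_r(C(R))$. We use induction on $r$, starting for $r=0$
with $\bbbq[t]/(t^2)$.

Recall the natural Hodge decomposition $C(R)=\bigoplus_pC^{(p)}(R)$. The operator
$b$ preserves the weight $p$, the operator $B$ raises it by one, and
$$
H_n(C^{(p)}(R))\cong H_n(\bbbs^p(\bbbl_R[1]))
$$
naturally in $R$, where $\bbbs^p$ is the derived symmetric power; see
\cite[4.5, 4.6]{Lod}. Suppose that $t+ut_1+\dots+u^{r-1}t_{r-1}$ is a cycle modulo
$u^r$. Taking components, we may assume $t_i\in C^{(i)}_{2i}(R)$, with $t_0=t$.
Then $Bt_{r-1}$ is a $b$--cycle in $C^{(r)}_{2r-1}(R)$.

Choose $R\subseteq R'$ as in \ref{gabber}. The morphism
$\bbbl_R\otimes^L_RR'\to\bbbl_{R'}$ is zero on $H_0$, so it factors through
$\tau_{\ge1}\bbbl_{R'}$. The complex $\bbbs^r((\tau_{\ge1}\bbbl_{R'})[1])$ has no
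homology below degree $2r$. Hence $Bt_{r-1}$ becomes a boundary over $R'$, say
$Bt_{r-1}=-bt_r$. Now $t+ut_1+\dots+u^rt_r$ is a cycle modulo $u^{r+1}$, and
$t\ne0$ in $R'$. This completes the induction.

Given such a pair $(R,t)$, let $A'$ be the quotient of $R$ by an ideal that is
maximal among those not containing $t$. Every nonzero ideal of $A'$ contains $t$,
so $\fm't=0$ by Nakayama's lemma. Set $J=\bbbq t$ and $A=A'/J$. Since $t$ vanishes
in $A$, the image of $t_1+ut_2+\dots+u^{r-1}t_r$ in $C(A)[u]$ is a cycle modulo
$u^r$. Thus the class of $\pi(t_1)$ lies in $\calz_{r-1}(C(A))$. Finally
$bt_1=-Bt=-1[t]$, and (\ref{eq:kappa}) gives $\kappa(\pi(t_1))=t$.
\end{proof}

\begin{rem}
Nonzero nilpotent elements that survive $r$ differentials can also be extracted
from the non-reduced algebras with acyclic cotangent complex in the recent
preprint \cite{QB}. The argument above does not need that stronger result.
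\end{rem}

\section{The Image of the Obstructions in Hochschild Homology}

\subsection{Statement of the main results}

\begin{theorem}\label{main}
Let $X$ be a separated scheme of finite type over $k$, let $S\subseteq X$ be
closed, and let $A'\to A$ be a small extension with kernel $J$. Then
$$
\bigl\{\,\sigma(\ob(\calf))\bigm|\calf\in\Perf_S(X_A)\,\bigr\}
\ \subseteq\ \sum_{r\ge1}\calb^S_r(X)\otimes J_r\,.
$$
If $k$ is algebraic over $\bbbq$, the two sides are equal. If in addition $X$ is
quasiprojective and $S=X$, every value is attained by a vector bundle.
\end{theorem}

The theorem determines which linear forms on Hochschild homology cut down the
obstruction spaces of all perfect complexes.

\begin{cor}\label{converse}
Let $k$ be algebraic over $\bbbq$. For a linear form $\lambda$ on
$\HH^S_{-2}(X)$, the following are equivalent.
\begin{enumerate}[\quad\rm (1)]
\item $\lambda\circ\sigma$ annihilates all obstructions of all objects of
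$\Perf_S(X)$.
\item $\lambda$ factors through $\HH^S_{-2}(X)\to\HC^S_{-2}(X)$.
\end{enumerate}
In particular, $\sigma$ annihilates all obstructions of all objects of
$\Perf_S(X)$ if and only if $\HH^S_{-2}(X)\to\HC^S_{-2}(X)$ is injective.
\end{cor}

\begin{proof}
By \ref{main} and \ref{deep}, condition (1) says that $\lambda$ vanishes on every
$\calb^S_r(X)$. By (\ref{eq:union}), this is condition (2).
\end{proof}

The implication from (2) to (1) is, for $S=X$, due to Pridham \cite{Pri}. For the
other implication we need a supply of perfect complexes.

\subsection{The Chern character on relative $K$--theory}

\begin{sit}\label{goodwillie}
For DG categories over $\bbbq$ there is a natural transformation from
nonconnective $K$--theory to negative cyclic homology over $\bbbq$. On $K_0$ it
lifts the Chern character of \ref{trace}. Goodwillie's theorem \cite{Go2} says
that it induces an equivalence on the relative theories of a nilpotent ideal in
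a $\bbbq$--algebra. Both theories satisfy Zariski descent and localization for
perfect complexes \cite{TT,Ke1}. So the equivalence holds as well for a nilpotent
thickening of noetherian $\bbbq$--schemes, with supports in any closed subset;
see \cite[Sect.~4]{CHSW}.

If $k$ is algebraic over $\bbbq$, it is a union of separable $\bbbq$--algebras,
and Hochschild complexes over $k$ and over $\bbbq$ are quasiisomorphic. The
thickening $X\subseteq X_A$ is split. We thus obtain in this case an isomorphism
\begin{equation}\label{eq:goodwillie}
\Ker\bigl(K_0(\calc_A)\to K_0(\calc)\bigr)\xto{\ \cong\ }
\Ker\bigl(\HC^-_0(\calc_A)\to\HC^-_0(\calc)\bigr)\,.
\end{equation}
\end{sit}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Set $M=C(\calc)$. We begin with the inclusion. For $\calf$ in $\calc_A$, the
normalized chain $\id_\calf$ is annihilated by $b$ and by $B$. The map in
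\ref{standard}(2) is a quasiisomorphism modulo $u$, hence modulo every power of
$u$. Together with \ref{kuenneth}, this shows that $\ch(\calf)$ lies in
$\calz_r(M\otimes C(A))$ for all $r$.

By \ref{Jprops}(3) we can choose a basis $(j_i)$ of $J$ and integers $r_i\ge0$
such that each $J_r$ is spanned by the $j_i$ with $r_i\ge r$. Let $(\lambda_i)$
be the dual basis. The form $\lambda_i$ vanishes on $J_{r_i+1}$, which means that
$\lambda_i\circ\kappa$ vanishes on $\calz_{r_i}(C(A))$. By \ref{formula} and
\ref{pairing}(1), the coefficient of $j_i$ in $\sigma(\ob(\calf))$ lies in
$\calb^S_{r_i}(X)$. As $\calb^S_0(X)=0$, the inclusion follows.

Now let $k$ be algebraic over $\bbbq$. Every element of $K_0(\calc_A)$ is the
class of an object, so the left-hand side is a group by \ref{formula}. It
therefore suffices to realize $y\otimes\kappa(x)$, where $y\in\calb^S_r(X)$ and
$x\in\calz_{r-1}(C(A))$ has degree $2$.

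Write $C(A)=k\oplus N$ as a mixed complex, with $N$ the kernel of
$C(A)\to C(k)$. Then $x\in\calz_{r-1}(N)$. Lemma \ref{pairing}(2) gives a
$D$--cycle $c\in(M\otimes N)[u]$ of degree $0$ with
$(\id\otimes\kappa)[c_0]=y\otimes\kappa(x)$. By \ref{standard}(2), it defines a
class in $\HC^-_0(\calc_A)$. That class restricts to zero on $X$, and its image in
Hochschild homology is $[c_0]$. By (\ref{eq:goodwillie}) there is an object
$\calf$ of $\calc_A$ with $\ch(\calf)=[c_0]$. Then
$\sigma(\ob(\calf))=\pm y\otimes\kappa(x)$ by \ref{formula}.

Finally, let $X$ be quasiprojective and $S=X$. Then
$[\calf]=[\cale]-[\cale']$ for vector bundles $\cale,\cale'$ on $X_A$. Choose a
surjection $\calo_{X_A}(-n)^m\to\cale'$ and let $\cale''$ be its kernel. The
classes of $\calf$ and of the vector bundle $\cale\oplus\cale''$ differ by a class
pulled back from $X$, so they give the same value.
\end{proof}

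\begin{rem}\label{fields}
Obstructions and traces commute with extension of the ground field. The
counterexamples below, constructed over $\bbbq$, thus remain counterexamples over
$\bbbc$.

The hypothesis on $k$ enters only through (\ref{eq:goodwillie}). For a larger
field, relative $K$--theory sees differentials over $\bbbq$ rather than over $k$,
and a class in Hochschild homology over $k$ need not come from one over $\bbbq$.
We do not know whether \ref{converse} holds for all schemes of finite type over
$\bbbc$.
\end{rem}

\section{Spaces on which Obstructions Survive}

In this section $A'\to A$ is the basic extension of \ref{milnor}, and we identify
its kernel with the ground field. By \ref{main}, this one extension produces an
obstruction that survives $\sigma$ on any $X$ over $\bbbq$ for which
$$
B:\HH^S_{-3}(X)\lto\HH^S_{-2}(X)
$$
is nonzero. If $\dim X\le2$, then $\HH^S_n(X)=0$ for $n<-2$, so all
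$\calb_r^S(X)$ vanish and $\sigma$ annihilates all obstructions. Dimension three
is thus the first in which an example can exist.

\subsection{Singular projective varieties}

\begin{theorem}\label{cones}
Let $X$ be one of the hypersurfaces
$$
\{x_0^5+\dots+x_3^5=0\}\subseteq\bbbp^4\qquad\text{or}\qquad
\{x_0^4+\dots+x_5^4=0\}\subseteq\bbbp^6
$$
over a field of characteristic zero. There is a vector bundle $\cale$ on $X_A$
with $\sigma(\ob(\cale))\ne0$. Consequently, $\Ker\sigma$ is not an obstruction
space for $\cale_0$, and $\sigma$ is not the map on obstruction spaces of a
morphism to an unobstructed deformation functor.
\end{theorem}

Each of these varieties is a cone with a single singular point. The first is a
normal threefold with trivial canonical sheaf. The second is a Fano fivefold,
and its singularity is terminal, since blowing up the vertex resolves it with
discrepancy $1$.

\begin{proof}
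We may work over $\bbbq$. The Hochschild--Kostant--Rosenberg map from the
sheafified Hochschild complex to $\bigoplus_p\Omega^p_X[p]$ takes $B$ to the
exterior derivative \cite[2.3]{Lod}. As $X$ is a reduced hypersurface,
$\bbbl_X\simeq\Omega^1_X$. So this map is a quasiisomorphism on the Hodge
components of weights $0$ and $1$. It therefore suffices to show that
$$
d:H^{p+3}(X,\Omega^p_X)\lto H^{p+3}(X,\Omega^{p+1}_X)
$$
is nonzero, with $p=0$ in the first case and $p=1$ in the second. Let $v$ be the
vector field that scales the last homogeneous coordinate. That coordinate does
not occur in the equation of $X$.

In the first case, $H^3(X,\calo_X)\cong H^4(\bbbp^4,\calo(-5))$ is spanned by
$(x_0\cdots x_4)^{-1}$. The operator $\iota_v\circ d=v$ acts on it by $-1$, so
$d\ne0$.

In the second case, $H^3(\calo_X)$, $H^4(\calo_X)$, $H^4(\calo_X(-1))$ and
$H^5(\calo_X(-1))$ vanish. By the Euler sequence, $\Omega^1_{\bbbp^6}|X$ has no
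cohomology in degrees $4$ and $5$. The conormal sequence then gives equivariant
isomorphisms
$$
H^4(X,\Omega^1_X)\cong H^5(X,\calo_X(-4))\cong H^6(\bbbp^6,\calo(-8))\,.
$$
The last space has as a basis the seven monomials $(x_0\cdots x_6\,x_i)^{-1}$, on
which $v$ acts by $-1$ or $-2$. Since $H^4(\calo_X)=0$, Cartan's formula shows
that $\iota_v\circ d$ is the action of $v$ on $H^4(X,\Omega^1_X)$. Hence $d$ is
injective on this nonzero space.
\end{proof}

\subsection{The Hilbert scheme of points of affine three--space}

\begin{sit}\label{local}
Let now $X=\bbba^3$ over $\bbbq$ and $S=\{0\}$. Then
$\HH^S_n(X)=H^3_S(X,\Omega_X^{n+3})$, and $B$ is the exterior derivative. It does
not annihilate the class of $(x_1x_2x_3)^{-1}$ in $H^3_S(X,\calo_X)$. So some
perfect complex $\calf$ over $P=A[x_1,x_2,x_3]$, supported at the origin, has
$\sigma(\ob(\calf))\ne0$.
\end{sit}

We replace this complex by a subscheme. The two steps below follow arguments of
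Roberts and Srinivas \cite{RS} and of Smoke \cite{Smo}.

\begin{lem}\label{cyclic}
There is an ideal $I\subseteq P$ such that $P/I$ is a finite free $A$--module,
is supported at the origin, and satisfies $\sigma(\ob(P/I))\ne0$.
\end{lem}

\begin{proof}
By \ref{formula} we may alter $[\calf]$ by classes pulled back from $X$. Set
$\fq_n=(x_1^n,x_2^n,x_3^n)\subseteq P$. The modules $P/\fq_n^s$ are pulled back
from $X$.

Let $H_a(\calf)$ be the lowest nonzero homology module. As $\calf$ is supported
at the origin, it agrees with its local cohomology, so
$$
\varinjlim_n\Hom_{D(P)}\bigl((P/\fq_n)[a],\calf\bigr)=H_a(\calf)\,.
$$
For suitable $m,n$ there is thus a morphism $(P/\fq_n)^m[a]\to\calf$ that is
surjective on $H_a$. Its cone has no homology in degrees $\le a$, and it has the
same homology as $\calf$ in degrees $>a+1$. Repeating this step, we arrive at a
module $V$ of finite length placed in an even degree. As $V$ is perfect over $P$,
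it has finite projective dimension over the Artin algebra $A$. Hence it is
$A$--free.

Choose $n$ such that $\fq=\fq_n$ annihilates $V$. The module $\fq^s/\fq^{s+1}$ is
free of rank $\binom{s+2}{2}$ over $P/\fq$, so it maps onto $V$ for large $s$.
Let $I$ be the kernel of $\fq^s\to V$. The exact sequence
$$
0\lto V\lto P/I\lto P/\fq^s\lto0
$$
shows that $P/I$ is perfect over $P$ and has the required properties.
\end{proof}

Call a complete local $\bbbc$--algebra {\em quasihomogeneous} if it is a quotient
of a power series ring by polynomials that are homogeneous for some positive
weights of the variables.

\begin{theorem}\label{hilb}
For some $n$, the Hilbert scheme $\Hilb^n(\bbba^3_\bbbc)$ has a closed point whose
complete local ring is not quasihomogeneous.
\end{theorem}

\begin{proof}
Extend scalars to $\bbbc$. The family $P/I$ is induced from the universal family
by a homomorphism $\hat\calo\to A$, where $\hat\calo$ is the complete local ring
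of the Hilbert scheme at the special fibre. Suppose that $\hat\calo$ is
quasihomogeneous. Then this homomorphism factors through the graded Artin algebra
$A_1$ obtained by killing all elements of sufficiently high weight.

Let $\calf_1$ be the universal family over $A_1$, and consider the small extension
$A_1\times_AA'\to A_1$, whose kernel is $J$. By naturality of obstructions,
$\ob(\calf_1)=\ob(P/I)$. But $\sigma(\ob(\calf_1))=0$ by \ref{Jprops}(2) and the
inclusion in \ref{main}. This contradicts \ref{cyclic}.
\end{proof}

\subsection{Compact complex manifolds}

To pass to the analytic category, we first restate \ref{cyclic} in terms of
matrices. A tilde denotes a lift to $A'$, and a bar denotes reduction modulo the
maximal ideal.

\begin{lem}\label{triple}
There are pairwise commuting square matrices $U_1,U_2,U_3$ over $A$ with
$$
\Tr\bigl(\bar U_1[\tilde U_2,\tilde U_3]\bigr)\ne0\qquad\text{in }J\,.
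$$
\end{lem}

\begin{proof}
Let $T_a$ be multiplication by $x_a$ on the free $A$--module $P/I$ of
\ref{cyclic}. Let $V$ be the special fibre of $P/I$, a module over
$P_0=\bbbq[x_1,x_2,x_3]$. For $P_0$--modules of finite length, the Koszul
resolution identifies $\Ext^{\bullet}(V',V'')$ with the cohomology of
$$
\Hom_\bbbq(V',V'')\otimes\Lambda(\theta_1,\theta_2,\theta_3)\,.
$$
The differential is the graded commutator with $\sum x_a\theta_a$, and the Yoneda
product is composition. Up to signs, the Atiyah class of $V$ is
$\sum\theta_c\,dx_c$, and
$$
\xi:=\ob(P/I)=\sum_{a<b}[\tilde T_a,\tilde T_b]\,\theta_a\theta_b\,.
$$
By \ref{trace}, the element $\sigma(\xi)\in H^3_S(X,\Omega^1_X)$ is a nonzero
multiple of $\sum_c\sigma(\theta_c\xi)\,dx_c$. As it does not vanish, one of the
commutators $\eta=[\tilde T_a,\tilde T_b]$ satisfies $\sigma(\eta\theta)\ne0$,
where $\theta=\theta_1\theta_2\theta_3$.

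Write $\eta=\sum_i\lambda_i({?})\,v_i$ with $v_i\in V$ and linear forms
$\lambda_i$ on $V$. Let $L=P_0/(x_1^n,x_2^n,x_3^n)$, with $n$ so large that $V$ is
an $L$--module. Let $f_i:L\to V$ be the module homomorphism with $f_i(1)=v_i$,
and let $g_i:V\to L$ be the linear map $v\mapsto\lambda_i(v)\cdot1$. Then
$g_i\theta$ defines a class in $\Ext^3(V,L)$, and $\eta=\sum f_ig_i$. By the trace
property of $\sigma$,
$$
0\ne\sigma(\eta\theta)=\sigma\Bigl(\sum_ig_if_i\,\theta\Bigr)\,.
$$
The endomorphism $\sum g_if_i$ of $L$ sends a polynomial $p$ to
$\Tr(p(\bar T)\eta)\cdot1$. Hence this trace is nonzero for some $p$, and we take
$(U_1,U_2,U_3)=(p(T),T_a,T_b)$.
\end{proof}

\begin{theorem}\label{analytic}
Let $Y$ be a compact complex manifold on which
$\partial:H^1(Y,\calo_Y)\to H^1(Y,\Omega^1_Y)$ is nonzero. Let $W$ be a complex
torus of dimension two, and put $X=Y\times W$. There is a holomorphic vector
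bundle $\cale_0$ on $X$ with an obstruction that is not annihilated by the
component
$$
\sigma_1:\Ext^2_X(\cale_0,\cale_0)\lto H^3(X,\Omega^1_X)
$$
of its semiregularity map. One may take for $Y$ the Calabi--Eckmann manifold
$S^3\times S^3$.
\end{theorem}

\begin{proof}
Extend scalars to $\bbbc$. Choose a $\bar\partial$--closed $(0,1)$--form
$\alpha_1$ on $Y$ such that $\partial\alpha_1$ is not $\bar\partial$--exact. Let
$\alpha_2,\alpha_3$ be a basis of the constant $(0,1)$--forms on $W$. Let
$U_1,U_2,U_3$ be the matrices of \ref{triple}, of size $n$, say. On the trivial
smooth bundle with fibre $A^n$, consider the operator
$$
\bar\partial+U_1\alpha_1+U_2\alpha_2+U_3\alpha_3\,.
$$
Locally $\alpha_a=\bar\partial h_a$. Since the $U_a$ commute, the columns of
$\exp(-\sum h_aU_a)$ form a frame that is annihilated by this operator. Its
kernel is therefore a locally free $\calo_X\otimes A$--module $\cale$.

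The obstruction to lifting $\cale$ is represented by the square of the lifted
operator, which is $\sum_{a<b}[\tilde U_a,\tilde U_b]\,\alpha_a\wedge\alpha_b$.
The Atiyah class of $\cale_0$ is represented, up to sign, by the $(1,1)$--part of
the curvature of $d+\sum\bar U_a\alpha_a$, which is $\bar U_1\,\partial\alpha_1$.
Hence $\sigma_1(\ob(\cale))$ is represented, up to sign, by
$$
\sum_{a<b}\Tr\bigl(\bar U_1[\tilde U_a,\tilde U_b]\bigr)\;
\partial\alpha_1\wedge\alpha_a\wedge\alpha_b\,.
$$
Its K\"unneth component in $H^1(Y,\Omega^1_Y)\otimes H^2(W,\calo_W)$ is the term
with $(a,b)=(2,3)$. That term is nonzero by \ref{triple} and the choice of the
forms.

For $Y=S^3\times S^3$ one has $H^1(Y,\calo_Y)\cong\bbbc$ and
$H^0(Y,\Omega^2_Y)=0$; see \cite{Bor}. As $H^1(Y,\bbbc)=0$, the Fr\"olicher
spectral sequence forces $\partial$ to be injective on $H^1(Y,\calo_Y)$.
\end{proof}

\begin{rem}
The extension used in this section is explicit, but the sheaves are not. They
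come from the isomorphism (\ref{eq:goodwillie}), and our argument gives no bound
for the ranks in \ref{cones} and \ref{analytic} or for the number of points in
\ref{hilb}.
\end{rem}

\end{document}
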